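\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Aone}{A.1}
\newtheorem*{Atwo}{A.2}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bu}{\bar u}

\begin{document}

\title[Global null controllability with optimal growth]{Global null controllability for degenerate parabolic equations with nonlocal term and optimal superlinear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35K65, 93B05; Secondary 35K55, 35B05}
\keywords{Degenerate parabolic equations, global null controllability, nonlocal term, weakly superlinear equations, sign changes}

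\begin{abstract}
We prove that the equation
$$u_t-\ell\Big(\int_0^1u\Big)(a(x)u_x)_x+f(t,x,u)=h\chi_\omega$$
can be driven to zero, in any time, from every $u_0\in L^2(0,1)$ such that $\ell(\int_0^1u_0)>0$. Here $\ell$ is only continuous, $a$ may be nondegenerate, weakly degenerate or strongly degenerate, and $|f(t,x,s)|\le |s|\,g(\log(e+|s|))^2$. For $g$ of regular growth, the condition $\int^\infty d\sigma/g(\sigma)=\infty$ is sufficient and cannot be weakened. In particular, the growth $|s|\log^p|s|$ is admissible exactly when $p\le 2$. For the semilinear heat equation this closes, in one space dimension, the gap $3/2\le p\le 2$ left by Fern\'andez-Cara and Zuazua. The main tool is a three-cylinder inequality obtained by counting sign changes.
\end{abstract}
\maketitle

\section{Introduction}

Let $T>0$, $Q=(0,T)\times(0,1)$, $\omega=(\alpha,\beta)\subset\subset(0,1)$ and $Q_\omega=(0,T)\times\omega$. This paper is about the control system
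\begin{equation}\label{P}
\left\{\begin{array}{ll}
u_t-\ell\big(\int_0^1u\big)(a(x)u_x)_x+f(t,x,u)=h\chi_\omega & \text{in } Q,\\
u(t,1)=0,\quad B_0u(t)=0 & \text{in }(0,T),\\
u(0,x)=u_0(x)&\text{in }(0,1).
\end{array}\right.
\end{equation}
All functions are real valued. The coefficients and the boundary operator $B_0$ are as follows.

\begin{Aone}
The function $\ell:\R\to\R$ is continuous. The function $a\in C([0,1])\cap C^1((0,1])$ is positive on $(0,1]$, and one of the following holds.
\begin{itemize}
\item[(N)] $a\in C^1([0,1])$ and $a(0)>0$.
\item[(W)] $a(0)=0$ and $xa'\le Ka$ for some $K\in[0,1)$.
\item[(S)] $a\in C^1([0,1])$, $a(0)=0$ and $xa'\le Ka$ for some $K\in[1,2)$. Moreover $a(x)/x^\theta$ is nondecreasing near $0$ for some $\theta\in(1,K]$ if $K>1$, or for some $\theta\in(0,1)$ if $K=1$.
\end{itemize}
We take $B_0u=u|_{x=0}$ in cases {\rm (N)} and {\rm (W)}, and $B_0u=(au_x)|_{x=0}$ in case {\rm (S)}.
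\end{Aone}

\begin{Atwo}
The function $g:[1,\infty)\to[1,\infty)$ is nondecreasing and locally Lipschitz, and $g(2\sigma)/g(\sigma)$ has a limit as $\sigma\to\infty$. The function $f(t,x,s)$ is measurable in $(t,x)$, locally Lipschitz in $s$ uniformly in $(t,x)$, and
$$|f(t,x,s)|\le |s|\,M(s),\qquad\text{where } M(s):=g\big(\log(e+|s|)\big)^2 .$$
\end{Atwo}

The growth restriction that we shall need is
\begin{equation}\label{O}
\int_1^\infty\frac{d\sigma}{g(\sigma)}=\infty .
\end{equation}

\begin{rem}
A constant $g$ covers every globally Lipschitz $f$ with $f(t,x,0)=0$. The choice $g(\sigma)=C\sigma$, with any $C\ge1$, allows the growth $|s|\log^2|s|$. The choice $g(\sigma)=C\sigma\log(e+\sigma)$ allows $|s|\log^2|s|\,(\log\log|s|)^2$. No sign condition is imposed, so the uncontrolled solutions may blow up.
\end{rem}

System \eqref{P} was studied by Demarque, L\'imaco and Viana \cite{DLV}. They assume that $a$ is nondecreasing and satisfies (W), that $\ell$ and $f$ are $C^1$ with bounded derivatives, and that $\ell(0)=1$. From a Carleman estimate and Liusternik's theorem they obtain null controllability for data that are small in the weighted space $H^1_a$. They leave three questions: strong degeneracy, boundary control, and global controllability. The later results on such models that we know of, for instance \cite{DLV2,CDLV,LBSY}, are also local. For constant $\ell$ and globally Lipschitz $f$, global null controllability in the degenerate cases is due to Alabau-Boussouira, Cannarsa and Fragnelli \cite{ACF}.

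For superlinear $f$ the problem is already delicate when $a\equiv\ell\equiv1$.
\begin{itemize}
\item Fern\'andez-Cara and Zuazua \cite{FZ} proved global null controllability if $f(s)=o(|s|\log^{3/2}|s|)$; see also Barbu \cite{Ba}. They also showed that it fails for some $f$ of growth $|s|\log^p|s|$ whenever $p>2$.
\item Le Balc'h \cite{LB} reached $p<2$ for Neumann conditions, but in large time and under sign conditions which exclude $f(s)=-s\log^p(1+|s|)$.
\item The exponent $3/2$ comes from the factor $\exp(C\|c\|_\infty^{2/3})$ in the cost of controlling a linear equation with potential $c$. Duyckaerts, Zhang and Zuazua \cite{DZZ} proved that this factor is optimal for systems in even space dimensions.
\end{itemize}
To our knowledge the range $3/2\le p\le2$ has remained open, even in one dimension.

Our main result removes the smallness of the data and reaches the threshold for the growth.

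\begin{thm}\label{main}
Assume {\rm A.1}, {\rm A.2} and \eqref{O}. For every $T>0$ and every $u_0\in L^2(0,1)$ with $\ell(\int_0^1u_0)>0$, there are a control $h\in L^2(Q_\omega)$ and a solution $u$ of \eqref{P} such that $u(T,\cdot)=0$.
\end{thm}

This contains the theorem of \cite{DLV}, since $\ell(\int_0^1u_0)$ is close to $1$ for the data considered there. Condition \eqref{O} is optimal.

\begin{thm}\label{sharp}
Assume {\rm A.1} with $\ell$ bounded. Let $g$ be as in {\rm A.2} with $\int_1^\infty d\sigma/g(\sigma)<\infty$, and let $f(s)=-|s|M(s)$. For every $T>0$ there is $u_0\in C_c^\infty(0,1)$ such that \eqref{P} has no solution on $[0,T]$, whatever the control $h\in L^2(Q_\omega)$.
\end{thm}

The method also answers the question of \cite{DLV} on boundary control.

\begin{thm}\label{bdry}
Assume {\rm A.1}, {\rm A.2} and \eqref{O}. Consider \eqref{P} with $h=0$ and with $u(t,1)=\tilde h(t)$ in place of $u(t,1)=0$. If $0<\inf\ell\le\sup\ell<\infty$, then for all $T>0$ and $u_0\in L^\infty(0,1)$ there are $\tilde h\in L^\infty(0,T)$ and a bounded solution with $u(T,\cdot)=0$. If we only assume $\ell(0)>0$, the same holds when $\|u_0\|_\infty$ is small enough.
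\end{thm}

The proof of Theorem \ref{main} has three ingredients. The first is a three-cylinder inequality (Proposition \ref{three}) with cost $e^{CN}$ for real potentials of size $N^2$. At that cost, the usual Carleman estimates allow only size $N^{3/2}$. The second is a weighted inequality on thin moving strips, in which the potential may grow from one strip to the next. Condition \eqref{O} says that these strips cover $Q$. The third is the observation that an interior control can prescribe the mass $\int_0^1u$, and hence the nonlocal coefficient.

The proof of Proposition \ref{three} uses several known ideas. One is Sturm's principle that sign changes can be followed backwards in time \cite{Ma}. Another is the positivity of determinants of solutions, due to Karlin and McGregor \cite{KM}. Zhu \cite{Zhu} recently applied the comparison principle to such determinants to prove observability from measurable sets. There the potential contributes a factor $e^{2n\|c\|_\infty T}$ on $n$-dimensional spaces, which would be too large here. The idea that a solution with few sign changes cannot grow fast is classical for harmonic functions in the plane; see \cite{NPS}.

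Section 2 collects the linear theory. Section 3 states the three-cylinder inequality and applies it to the linearized problem. Section 4 proves the three theorems, and the Appendix proves Proposition \ref{three}.

\section*{Further Comments}

\begin{enumerate}
\item The hypothesis $\ell(\int_0^1u_0)>0$ only says that the equation is forward parabolic at $t=0$. Theorem \ref{main} asserts the existence of a controlled solution. For uniqueness, see Remark \ref{uniq}.
\item The bound $K<2$ cannot be relaxed: the linear equation with $a(x)=x^2$ is not null controllable \cite{CMV}.
\item We do not know whether the existence of $\lim g(2\sigma)/g(\sigma)$ can be dropped from Theorem \ref{main}. Our argument is scalar and one-dimensional, so it does not settle the range $3/2\le p\le2$ in higher dimensions.
\end{enumerate}

\section{Preliminary Results}

We write $\|\cdot\|_p$ for $L^p$ norms. Let $H^1_a$ be the space of those $u\in L^2(0,1)$ that are locally absolutely continuous on $(0,1]$ and satisfy $\sqrt a\,u_x\in L^2(0,1)$, $u(1)=0$ and, in cases (N) and (W), $u(0)=0$. Let $Au=-(au_x)_x$ be the self-adjoint operator associated with the Dirichlet form $\int_0^1au_xv_x$ on $H^1_a$. A \emph{solution} of \eqref{P} is a weak solution $u\in C([0,T];L^2)\cap L^2(0,T;H^1_a)$ with $f(\cdot,\cdot,u)\in L^2(Q)$.

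By A.1 we have $a(x)\ge a_0x^{K'}$ for some $a_0>0$ and $K'\in(1,2)$. Hence
\begin{equation}\label{point}
|u(x)|\le Cx^{(1-K')/2}\|\sqrt a\,u_x\|_2\qquad(u\in H^1_a),
\end{equation}
and $H^1_a$ is compactly embedded in $L^q(0,1)$ for some $q>2$. The semigroup $e^{-tA}$ is a contraction on every $L^p$. By \cite[Theorem 2.4.2]{Da} and interpolation, there are $\vartheta,C_A>0$ such that
\begin{equation}\label{ultra}
\|e^{-tA}u\|_\infty\le C_A\,t^{-2\vartheta/p}\|u\|_p\qquad(2\le p<\infty,\ t>0).
\end{equation}

\begin{rem}
Under \eqref{O}, the limit in A.2 is at most $2$, and $g(\sigma)=o(\sigma)$ if it is less than $2$. Replacing $g(\sigma)$ by $g(\sigma)+\sigma$ preserves \eqref{O}, by Cauchy's condensation test. So, except in the proof of Theorem \ref{sharp}, we assume \eqref{O} and
\begin{equation}\label{greg}
\sigma\le g(\sigma)\le C\sigma^2,\qquad \lim_{\sigma\to\infty}g(2\sigma)/g(\sigma)=2 .
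\end{equation}
\end{rem}

Fix $L\ge1$ and let $\Lambda$ be the set of measurable functions $\lambda:(0,T)\to[1,L]$. For $\lambda\in\Lambda$, $c\in L^\infty(Q)$, $F\in L^2(Q)$ and $h\in L^2(Q_\omega)$, consider
\begin{equation}\label{lin}
z_t+\lambda(t)Az+cz=F+h\chi_\omega,\qquad z(0)=z_0\in L^2(0,1).
\end{equation}
The new time $t'=\int_0^t\lambda$ reduces this problem to the case $\lambda\equiv1$. The next statement is standard; it follows from the energy estimates and the Aubin--Lions lemma.

\begin{prop}\label{wp}
Problem \eqref{lin} has a unique solution $z\in C([0,T];L^2)\cap L^2(0,T;H^1_a)$. If $z_0\in H^1_a$, then $z\in H^1(0,T;L^2)\cap L^2(0,T;D(A))\cap C([0,T];H^1_a)$, with the corresponding estimate. When $\lambda$ ranges over $\Lambda$ and $(c,F,h,z_0)$ over a bounded set, the solutions form a relatively compact subset of $L^2(Q)$. If $z_0$ is fixed, $(\lambda_n,c_n)\to(\lambda,c)$ boundedly and a.e., and $(F_n,h_n)\rightharpoonup(F,h)$ in $L^2$, then $z_n\to z$ in $L^2(Q)$ and $z_n(T)\rightharpoonup z(T)$ in $L^2(0,1)$.
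\end{prop}

The only controllability theorem that we quote is the following. \emph{Under {\rm A.1}, if $\lambda\equiv1$ and $F=0$, every $z_0\in L^2(0,1)$ admits a control with $z(T)=0$ and $\|h\|_2\le C\|z_0\|_2$, where $C$ depends only on $a,\omega,T$ and a bound for $\|c\|_\infty$.} See \cite{ACF} for (W) and (S), and \cite{FI,IY} for (N). We use it in this form.

\begin{prop}\label{linnull}
Let $\lambda\in\Lambda$, $\|c\|_\infty\le M_0$, $F=0$ and $z_0\in L^\infty(0,1)$. There is a control such that the solution of \eqref{lin} satisfies $z(T)=0$ and $\|h\|_2+\|z\|_\infty\le C\|z_0\|_\infty$, with $C=C(a,\omega,T,L,M_0)$.
\end{prop}

\begin{proof}
After the change of time the horizon lies in $[T,LT]$. We control on $(0,T)$ and extend by zero. It remains to bound $\|z\|_\infty$. Let $w_t+Aw=h\chi_\omega$, $w(0)=0$. By Proposition \ref{wp} and \eqref{point}, $|w|\le m:=C\|h\|_2$ for $x\ge\alpha$. Testing with $(\pm w-m)_+$, which vanishes on $\omega$, gives $|w|\le m$ everywhere. Duhamel's formula and Gronwall's lemma now bound $z$.
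\end{proof}

\section{The linearized problem associated to \eqref{P}}

\subsection{A three-cylinder inequality}

The following local estimate involves no boundary conditions. Its proof is in the Appendix.

\begin{prop}\label{three}
For each $\nu\in(0,1)$ there are $C_0,N_*\ge1$ with the following property. Let $N\ge N_*$ and
$$\tau=\frac{\nu}{16N},\qquad D=(0,\tau)\times(-2,5),\qquad D'=(0,\tau)\times(2,5).$$
Let $a\in C^1([-2,5])$ satisfy $\nu\le a\le1/\nu$ and $|a'|\le1/\nu$, and let $c$ be measurable with $|c|\le N^2$. If $\varphi\in H^1(0,\tau;L^2(-2,5))\cap L^2(0,\tau;H^2(-2,5))$ and $\varphi_t-(a\varphi_x)_x+c\varphi=G$ in $D$, then
$$\int_0^1|\varphi(\tau,x)|\,dx\le e^{-N}\iint_D|\varphi|+e^{C_0N}\Big(\iint_{D'}|\varphi|+\iint_D|G|\Big).$$
\end{prop}

\subsection{A weighted inequality}

For $G\in L^2(Q)$, the adjoint problem of \eqref{lin} is
\begin{equation}\label{adj}
-\varphi_t+\lambda(t)A\varphi+c\varphi=G,\qquad\varphi(T)=0 .
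\end{equation}
Fix $(\alpha',\beta')\subset\subset\omega$ and $d\in C^2([0,1])$ with $d(x)=x$ on $[0,\alpha']$, $d(x)=1-x$ on $[\beta',1]$, and $0<d<1$ on $(0,1)$. Put
$$\gamma(t)=\frac4T\Big(t-\frac T2\Big)_+,\qquad \xi(t,x)=d(x)-\gamma(t).$$
Let $0<\delta<\alpha$. Choose $\nu\in(0,1)$ such that $\nu\le a\le1/\nu$ and $|a'|\le1/\nu$ on $[\delta/4,1]$. Let $C_0$ be given by Proposition \ref{three}, let $R\ge2(C_0+1)$ be a power of $2$, and set
$$\kappa=\min\Big\{\frac{\delta}{100},\frac T4,\frac{\alpha'-\alpha}5,\frac{\beta-\beta'}5\Big\}.$$
For a large parameter $N$, define
$$N_j=R^jN,\quad W_j=e^{N_j}\quad(j\ge0),\qquad r_j=\frac{\kappa N_j}{g(N_{j+22})}\quad(j\ge1).$$
With $\xi_1=\delta/2$ and $\xi_{j+1}=\xi_j+r_j$, the strips are the following subsets of $Q$:
$$S_0=\{\xi<\xi_1\},\qquad S_j=\{\xi_j\le\xi<\xi_{j+1}\}\quad(j\ge1).$$
By \eqref{greg}, for all large $N$,
\begin{equation}\label{widths}
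r_j\le\kappa,\qquad 1/r_1\le CN,\qquad r_i\ge r_j/2\ \text{ if }|i-j|\le10,
\end{equation}
where $C$ does not depend on $N$. Since $\int_{N_i}^{N_{i+1}}d\sigma/g\le RN_i/g(N_i)$, condition \eqref{O} gives $\sum r_j=\infty$. Therefore \emph{finitely many strips cover $Q$}. Note also that
\begin{equation}\label{where}
(3T/4,T)\times(0,1)\subset S_0,\qquad E_\delta:=\{(t,x)\in Q:\ t\le T/2,\ d(x)\ge\delta\}\subset\bigcup_{j\ge13}S_j .
\end{equation}

\begin{prop}\label{weighted}
Fix $\delta$ as above and $M_0>0$. For every sufficiently large $N$ there is $C_N$ such that, whenever $\lambda\in\Lambda$ and
\begin{equation}\label{pot}
|c|\le M_0\ \text{ on }S_0\cup S_1,\qquad |c|\le g(N_{j+12})^2\ \text{ on }S_j\ \text{ for all }j\ge0,
\end{equation}
the solution of \eqref{adj} satisfies
\begin{equation}\label{W}
\sum_{j\ge0}W_j\iint_{S_j}|\varphi|\le\sum_{j\ge0}W_{j+11}\iint_{S_j}|G|+C_N\iint_{Q_\omega}|\varphi| .
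\end{equation}
\end{prop}

\begin{proof}
The change of time $t'=\int_0^t\lambda$ replaces $c$ and $G$ by $c/\lambda$ and $G/\lambda$. It preserves \eqref{pot} and the integrals of $|G|$, and it multiplies the integrals of $|\varphi|$ by factors in $[1,L]$. The new horizon is at most $LT$, and $\gamma$ remains nondecreasing with Lipschitz constant at most $4/T$. We use nothing else about $\gamma$, so we may take $\lambda\equiv1$. Extend $\varphi$, $G$ and $c$ by zero beyond the final time, and write
$$X_j=\iint_{S_j}|\varphi|,\qquad G_j=\iint_{S_j}|G|,\qquad O_j=\iint_{S_j\cap Q_\omega}|\varphi| .$$
We claim that, for every $j\ge0$,
\begin{equation}\label{rec}
X_j\le e^{-N_j}\sum_{|i-j|\le10}X_i+e^{C_0N_j}\Big(\sum_{j<i\le j+10}X_i+\sum_{|i-j|\le10}G_i\Big)+O_j .
\end{equation}

\noindent\textbf{The case $j\ge1$.} Write $r=r_j$ and $\tau=\nu/(16N_j)$. For a time $t_0$, put $x_0=\xi_j+\gamma(t_0)$. The set $\{x\le\alpha:(t_0,x)\in S_j\}$ lies in $[x_0,x_0+r]$, and it is empty unless $x_0\le\alpha$. If $x_0\le\alpha$, consider
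$$D(t_0)=(t_0,t_0+r^2\tau)\times(x_0-2r,x_0+5r),\qquad D'(t_0)=D(t_0)\cap\{x>x_0+2r\}.$$
In $D(t_0)$ we have $\delta/4<x<\alpha'$ and $0\le\gamma(t)-\gamma(t_0)\le4r^2/T\le r$. Thus $\xi_j-3r<\xi<\xi_j+5r$ in $D(t_0)$, and $\xi>\xi_{j+1}$ in $D'(t_0)$. By \eqref{widths}, $D(t_0)$ meets only strips $S_i$ with $|i-j|\le10$, and $D'(t_0)$ meets only those with $j<i\le j+10$. In particular,
$$r^2|c|\le r^2g(N_{j+22})^2\le N_j^2\quad\text{in }D(t_0).$$
Apply Proposition \ref{three}, with parameter $N_j$, to $(s,y)\mapsto\varphi(t_0+r^2(\tau-s),x_0+ry)$. This gives
$$\int_{x_0}^{x_0+r}|\varphi(t_0,x)|\,dx\le\frac{e^{-N_j}}{r^2}\iint_{D(t_0)}|\varphi|+\frac{e^{C_0N_j}}{r^2}\Big(\iint_{D'(t_0)}|\varphi|+r^2\iint_{D(t_0)}|G|\Big).$$
Integrate in $t_0$. A given point belongs to $D(t_0)$ for a set of times $t_0$ of measure at most $r^2$, which cancels the factors $r^{-2}$. The part of $S_j$ in $\{x\ge\beta\}$ is treated in the same way in the variable $1-x$, with boxes lying in $\{x>\beta'\}$. Adding the two estimates and $O_j$ gives \eqref{rec}.

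\noindent\textbf{The case $j=0$.} Let $\zeta=\zeta_0((\xi-\xi_1)/r_1)$, where $\zeta_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The derivatives of $\zeta$ vanish outside $S_1$, and $|\zeta_t|+|(a\zeta_x)_x|\le Cr_1^{-2}$. Multiply \eqref{adj} by $\zeta\varphi/\sqrt{\varphi^2+\ep^2}$, integrate by parts, drop the nonnegative term containing $\varphi_x^2$, and let $\ep\to0$. We obtain
$$-\frac{d}{dt}\int_0^1\zeta|\varphi|\le M_0\int_0^1\zeta|\varphi|+\int_0^1\zeta|G|+Cr_1^{-2}\int_0^1\chi_{S_1}|\varphi| .$$
Gronwall's lemma and \eqref{widths} give $X_0\le CN^2(X_1+G_0+G_1)$, with $C$ independent of $N$. For large $N$ this implies \eqref{rec}.

Finally, multiply \eqref{rec} by $W_j$ and sum over $j$. The choice of $R$ gives $W_je^{C_0N_j}\le W_{j+1}^{1/2}$, so
$$\sum_jW_jX_j\le\sum_i\big(21+10W_i^{1/2}\big)X_i+21\sum_iW_{i+11}^{1/2}G_i+\sum_jW_jO_j .$$
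All these sums are finite. If $W_0^{1/2}\ge42$, the first sum on the right is at most half of the left-hand side, and \eqref{W} follows.
\end{proof}

\subsection{A controllability result for the linear system}

By duality, a source supported in $E_\delta$ can be compensated from $\omega$, with a pointwise bound on the state.

\begin{prop}\label{comp}
In the setting of Proposition \ref{weighted}, let $z_0=0$ and let $F\in L^\infty(Q)$ vanish outside $E_\delta$. There is a control with $\|h\|_\infty\le C_N\|F\|_\infty$ for which the solution of \eqref{lin} satisfies
$$|z|\le\|F\|_\infty\,W_{j+11}/W_{13}\quad\text{on }S_j,\quad\text{for all }j\ge0 .$$
\end{prop}

\begin{proof}
By \eqref{where}, $|\iint_QF\varphi|$ is at most $\|F\|_\infty/W_{13}$ times the right-hand side of \eqref{W}. Apply the Hahn--Banach theorem to the functional $(G,\varphi|_{Q_\omega})\mapsto\iint_QF\varphi$, which is defined on a subspace of $L^1(Q)\times L^1(Q_\omega)$. It yields functions $z$ and $h$ with the stated bounds such that
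$$\iint_QF\varphi=\iint_QzG-\iint_{Q_\omega}h\varphi\qquad\text{for all }G\in L^2(Q).$$
The solution of \eqref{lin} with this control satisfies the same identity, so it equals $z$.
\end{proof}

\section{Main Results}

\subsection{Uniformly positive nonlocal coefficients}

Let $\cB:L^2(0,1)\to[1,L]$ be continuous. Abbreviating $f(t,x,u)$ to $f(u)$, we first study
\begin{equation}\label{PB}
u_t+\cB(u(t))Au+f(u)=h\chi_\omega,\qquad u(0)=u_0 .
\end{equation}
We begin with a source that is allowed to act on almost the whole interval.

\begin{lem}\label{ref}
Let $u_0\in L^\infty(0,1)$ and $\ep\in(0,1)$. There are $\delta\in(0,\alpha)$, $C_*>0$ and, for each $\lambda\in\Lambda$, functions $\bu_\lambda$ and $F_\lambda$ bounded by $C_*$, such that $F_\lambda=0$ outside $E_\delta$ and
$$\partial_t\bu_\lambda+\lambda A\bu_\lambda+f(\bu_\lambda)=F_\lambda,\qquad\bu_\lambda(0)=u_0,\qquad|\bu_\lambda|\le\ep\ \text{ for }t\ge T/2 .$$
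If $\lambda_n\to\lambda$ a.e., then $\bu_{\lambda_n}\to\bu_\lambda$ and $F_{\lambda_n}\to F_\lambda$ in $L^2(Q)$.
\end{lem}

\begin{proof}
Put $u^*(t)=(1-2t/T)_+\,e^{-(\int_0^t\lambda)A}u_0$ and $F^*=u^*_t+\lambda Au^*+f(u^*)$. The function $F^*$ is bounded uniformly in $\lambda$ and vanishes for $t>T/2$. Let $F_\lambda=F^*\chi_{\{d\ge\delta\}}$. Truncate the argument of $f$ at $\pm(\|u_0\|_\infty+1)$, and let $\bu_\lambda$ solve the resulting globally Lipschitz problem with source $F_\lambda$. Fix $p>\max\{2,2\vartheta\}$. Duhamel's formula, \eqref{ultra} and Gronwall's lemma give
$$\|\bu_\lambda-u^*\|_\infty\le C\,|\{d<\delta\}|^{1/p},$$
with $C$ independent of $\lambda$ and $\delta$. For small $\delta$ this is at most $\ep$, so the truncation is inactive. The convergence of $F_{\lambda_n}$ follows from its formula. That of $\bu_{\lambda_n}$ follows from Proposition \ref{wp} and uniqueness for the Lipschitz problem.
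\end{proof}

\begin{prop}\label{glob}
For every $u_0\in L^\infty(0,1)$ there are $h\in L^2(Q_\omega)$ and a bounded solution of \eqref{PB} with $u(T)=0$. If $\|u_0\|_\infty$ is small enough, we can also ensure $\|u\|_\infty\le C\|u_0\|_\infty$.
\end{prop}

\begin{proof}
\textbf{Claim 1:} for each $\ep\in(0,1)$ there is a bounded controlled solution with $\|u(T)\|_\infty\le2\ep$.

Take $\delta$, $C_*$, $\bu_\lambda$ and $F_\lambda$ from Lemma \ref{ref}, and set $f_\lambda(s)=f(\bu_\lambda+s)-f(\bu_\lambda)$. Then $|f_\lambda(s)|\le C|s|M(s)$, uniformly in $\lambda$. For $|s|\le C_*$ this is the local Lipschitz property, and for $|s|>C_*$ it follows from $M(2s)\le CM(s)$. After multiplying $g$ by a constant, we have $|f_\lambda(s)|\le|s|M(s)$.

Construct the strips with this $g$ and this $\delta$. Take $N$ so large that Proposition \ref{weighted} holds with $M_0=M(1)$ and that $C_*W_{12}/W_{13}\le\ep$. Define $\rho\in L^\infty(Q)$ by
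$$\rho=C_*W_{j+11}/W_{13}\quad\text{on }S_j .$$
Then $\rho\le\ep$ on $S_0\cup S_1$, and $\log(e+\rho)\le\log(e+W_{j+11})\le N_{j+12}$ on $S_j$. Hence every potential with $|c|\le M(\rho)$ satisfies \eqref{pot}.

Fix $\eta>0$. Given $U\in L^2(Q)$, let $\lambda(t)=\cB(U(t))$, let $w$ be the truncation of $U-\bu_\lambda$ to $[-\rho,\rho]$, and put
$$c=\frac{w\,f_\lambda(w)}{w^2+\eta},\qquad\text{so that }|c|\le M(\rho).$$
Let $\Phi(U)$ be the set of all functions $\bu_\lambda+z$ such that
$$z_t+\lambda Az+cz=-F_\lambda+h\chi_\omega,\qquad z(0)=0,\qquad|z|\le\rho,$$
for some $h$ with $\|h\|_\infty\le C_NC_*$. This set is convex, and it is nonempty by Proposition \ref{comp}. By Proposition \ref{wp}, all the sets $\Phi(U)$ lie in one compact convex subset of $L^2(Q)$.

The graph of $\Phi$ is closed. Indeed, suppose that $U_n\to U$ and that $V_n\in\Phi(U_n)$ converges to $V$. Along a subsequence $\lambda_n\to\lambda$ a.e. By Lemma \ref{ref} we may also assume that $c_n\to c$ a.e., and we may assume that the controls converge weakly. Proposition \ref{wp} then gives $V\in\Phi(U)$.

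Kakutani's theorem provides $U_\eta\in\Phi(U_\eta)$. At this fixed point $w=z$, and therefore
$$|cz-f_\lambda(z)|=\frac{\eta\,|f_\lambda(z)|}{z^2+\eta}\le M(\rho)\sqrt\eta .$$
So $U_\eta$ solves \eqref{PB} up to an additional source that tends to zero uniformly with $\eta$. The controls are bounded independently of $\eta$, and $|U_\eta|\le C_*+\rho$. By \eqref{where}, $|U_\eta|\le2\ep$ for $t>3T/4$. Letting $\eta\to0$ along a subsequence and using Proposition \ref{wp}, we obtain Claim 1.

\noindent\textbf{Claim 2:} the proposition holds when $\|u_0\|_\infty$ is small.

Let $C$ be the constant of Proposition \ref{linnull} for $M_0=M(1)$, and suppose that $\rho:=C\|u_0\|_\infty\le1$. Repeat the preceding argument with this constant $\rho$ and with $\bu_\lambda=F_\lambda=0$. In the definition of $\Phi$, now require $z(0)=u_0$, $z(T)=0$, $|z|\le\rho$ and $\|h\|_2\le\rho$. The sets $\Phi(U)$ are nonempty by Proposition \ref{linnull}, and the condition $z(T)=0$ passes to both limits by Proposition \ref{wp}.

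For general $u_0$, use Claim 1 on $(0,T/2)$ and Claim 2 on $(T/2,T)$.
\end{proof}

Unbounded data are handled by a short free evolution.

\begin{lem}\label{local}
Let $u_0\in L^2(0,1)$ and $h=0$. On some interval $[0,t_0]$ with $t_0>0$, problem \eqref{PB} has a solution such that $u(t)\in L^\infty(0,1)$ for $0<t\le t_0$.
\end{lem}

\begin{proof}
Put $b=2C_A\|u_0\|_2$. Let $Z$ be the closed convex set of those $w\in L^2((0,t_0)\times(0,1))$ with $\|w(t)\|_2\le2\|u_0\|_2$ and $\|w(t)\|_\infty\le bt^{-\vartheta}$ for a.e.\ $t$. For $w\in Z$ we have $|f(w)|\le M(bt^{-\vartheta})|w|$, and $M(bt^{-\vartheta})\le C(1+|\log t|)^4$ by \eqref{greg}. Let $u$ solve $u_t+\cB(w(t))Au=-f(w)$, $u(0)=u_0$, and put $I=\int_0^{t_0}M(bt^{-\vartheta})\,dt$. Duhamel's formula, split at $t/2$ for the second bound, gives
$$\|u(t)\|_2\le(1+2I)\|u_0\|_2,\qquad\|u(t)\|_\infty\le\big(\tfrac12+2^{\vartheta+1}I\big)bt^{-\vartheta}.$$
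For small $t_0$, the map $w\mapsto u$ therefore sends $Z$ into itself. The functions $f(w)$ are bounded in $L^2$, so the map is continuous and compact by Proposition \ref{wp}. Schauder's theorem gives a fixed point.
\end{proof}

\subsection{Global null controllability for the nonlinear system}

\begin{proof}[Proof of Theorem \ref{main}]
Multiplying $a$ and dividing $\ell$ by the same positive constant, we may assume $\ell(\int_0^1u_0)=2$. Apply Lemma \ref{local} with $\cB(u)$ equal to the truncation of $\ell(\int_0^1u)$ to $[1,3]$. Since $\int_0^1u(t)$ is continuous, the truncation is inactive for small $t$. So \eqref{P} has a solution with $h=0$ on some $[0,t_0]$ with $t_0<T$. We can choose $t_0$ such that $u(t_0)\in H^1_a\cap L^\infty$ and $\ell(m_0)\ge1$, where $m_0=\int_0^1u(t_0)$.

Fix $t_1\in(t_0,T)$. Proposition \ref{glob}, with the constant $\cB\equiv\ell(m_0)$, gives a bounded $y$ and a control $h_1\in L^2$ such that
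$$y_t+\ell(m_0)Ay+f(y)=h_1\chi_\omega\ \text{ on }(t_0,t_1),\qquad y(t_0)=u(t_0),\qquad y(t_1)=0 .$$
Extend $y$ and $h_1$ by zero to $(t_1,T]$. By Proposition \ref{wp}, $y\in H^1(t_0,T;L^2)$. Let $m$ be the continuous function that equals $m_0$ on $[t_0,t_1]$, is affine on $[t_1,T]$, and vanishes at $T$. Then
$$y_t+\ell(m(t))Ay+f(y)=h_1\chi_\omega\quad\text{on }(t_0,T).$$
Take $\zeta\in C_c^\infty(\omega)$ with $\int_0^1\zeta=1$, and define on $[t_0,T]$
$$\mu(t)=m(t)-\int_0^1y(t),\qquad u=y+\mu(t)\zeta .$$
Then $\mu\in H^1(t_0,T)$, $\mu(t_0)=\mu(T)=0$ and $\int_0^1u(t)=m(t)$. Hence $u$ continues the solution of \eqref{P} up to time $T$, with the control
$$h=h_1\chi_\omega+\mu'\zeta+\ell(m)\,\mu\,A\zeta+f(y+\mu\zeta)-f(y).$$
Each term is square integrable and vanishes outside $\omega$. Finally, $u(T)=0$.
\end{proof}

\begin{rem}\label{uniq}
If $u_0\in H^1_a\cap L^\infty$, we can take $t_0=0$, and $u$ is bounded. Suppose also that $\ell$ is locally Lipschitz, and positive on the closed segment between $0$ and $\int_0^1u_0$, as it is in \cite{DLV}. Then $u$ is the only bounded solution associated with $h$. Indeed, if $v$ is another one, $w=u-v$ satisfies
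$$w_t+\ell(m)Aw=\big(\ell(\textstyle\int_0^1v)-\ell(m)\big)Av+f(v)-f(u).$$
Thus $\frac{d}{dt}\|w\|_2^2\le C(1+\|\sqrt a\,v_x\|_2^2)\|w\|_2^2$, and $w=0$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{bdry}]
We use the usual extension of the domain. Normalize $\inf\ell=1$. For $1<x\le2$ set $a(x)=a(1)x^{a'(1)/a(1)}$, $f=0$ and $u_0=0$. After rescaling $(0,2)$ to $(0,1)$, assumptions A.1 and A.2 still hold. Apply Proposition \ref{glob} on $(0,2)$, with a control region compactly contained in $(1,2)$ and with $\cB(u)=\ell(\int_0^1u)$. Then restrict the solution to $(0,1)$ and take $\tilde h(t)=u(t,1)$.

If we only know that $\ell(0)>0$, we first truncate $\ell$ to $[\ell(0)/2,2\ell(0)]$. For small data, the bound $\|u\|_\infty\le C\|u_0\|_\infty$ shows that the truncation is inactive.
\end{proof}

\subsection{Optimality of the growth condition}

We adapt the localized test function argument of \cite{FZ} to a general $g$.

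\begin{proof}[Proof of Theorem \ref{sharp}]
Let $g_0(\sigma)=\min\{g(\sigma),\sigma^2\}$, and let $g_1(\sigma)=\int_{\sigma-1}^\sigma g_0$ for $\sigma\ge2$. Then $g_1\le g_0$, $0\le g_1'\le g_0$ and $\int^\infty d\sigma/g_1<\infty$. For $\ep\in(0,1)$ and small $y>0$, define $\psi(y)$ by
$$\int_{\psi(y)}^\infty\frac{d\sigma}{g_1(\sigma)}=\ep y .$$
Then $\psi(0^+)=\infty$, $|\psi'|\le\ep g_0(\psi)$ and $|\psi''|\le\ep^2g_0(\psi)^2$.

Let $J=(\alpha/3,2\alpha/3)$. Choose $\zeta\in C^2(J)$ with $0<\zeta\le1$ and $\zeta=e^{-2\psi(\operatorname{dist}(x,\partial J))}$ near $\partial J$. There we have $|\zeta'|+|\zeta''|\le8\ep g_0(\psi)^2\zeta$, so the extension of $\zeta$ by zero is $C^2$. Fix $\ep$ so small that $\|\ell\|_\infty|A\zeta|\le\frac12g_0(\psi)^2\zeta$ near $\partial J$. We claim that
\begin{equation}\label{young}
\|\ell\|_\infty|s|\,|A\zeta|\le\tfrac12|s|M(s)\zeta+C\qquad\text{on }J,\ \text{ for all }s\in\R .
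\end{equation}
Near $\partial J$, we have $g_0(\psi)^2\le M(s)$ if $|s|\ge e^\psi$, and $|s|g_0(\psi)^2\zeta\le\psi^4e^{-\psi}$ otherwise. On the rest of $J$, $\zeta$ is bounded away from zero and $M(s)\to\infty$ as $|s|\to\infty$. This proves \eqref{young}.

Let $u$ be a solution on $[0,T]$ and put $Y(t)=\int_0^1u\zeta$. The control does not act on $J$. When $Y>0$ we have $\int_{\{|u|\ge Y/2\}}|u|\zeta\ge Y/2$, so \eqref{young} yields
$$Y'\ge\frac12\int_0^1|u|M(u)\zeta-C\ge\frac14YM(Y/2)-C .$$
If $Y(0)$ is large, it follows that $Y'\ge\frac18YM(Y/2)$ on $[0,T]$, whence
$$T\le8\int_{Y(0)}^\infty\frac{ds}{sM(s/2)} .$$
This integral converges, because $\int^\infty d\sigma/g^2<\infty$. We reach a contradiction by taking $\int_0^1u_0\zeta$ large enough.
\end{proof}

\appendix

\section{Proof of Proposition \ref{three}}

In this appendix, constants depend only on $\nu$. We write
$$Pu=u_t-(au_x)_x+cu,\qquad\cR=[0,\tau]\times[-1,4].$$
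In Lemmas \ref{few}--\ref{sup}, $\tau\in(0,\nu/4]$ is arbitrary, the coefficients are smooth on $[0,\tau]\times[-2,5]$, and
\begin{equation}\label{coef}
\nu\le a\le1/\nu,\qquad|a'|\le1/\nu,\qquad1\le c\le\tau^{-2}.
\end{equation}
A \emph{solution in $\cR$} is a function that is continuous on $\cR$ and satisfies $Pu=0$ classically in $(0,\tau]\times(-1,4)$. We fix such a solution $u$ and a number $\eta\ge0$ with
\begin{equation}\label{hypu}
|u|\le1\ \text{ in }\cR,\qquad|u|\le\eta\ \text{ in }[0,\tau]\times[3,4].
\end{equation}

The plan is as follows. We approximate $u$ by a solution $y$ with few sign changes, and we construct a solution $v$ that oscillates many times in $(3,4)$. If $y(\tau,\cdot)$ were large somewhere in $[0,1]$, a combination of $y$ and $v$ would have too many sign changes.

\begin{lem}\label{few}
For every integer $k\ge1$ there is a solution $y$ in $\cR$ such that $|y(t,-1)|\le1$, $y(t,4)=0$, the function $y(0,\cdot)$ changes sign at most $k+1$ times, and
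$$\|y(\tau)-u(\tau)\|_\infty\le\eta+\ep_k,\qquad\text{where }\ep_k:=C\tau^{-1/4}e^{-\nu k^2\tau/16}.$$
\end{lem}

\begin{proof}
Let $\mathcal U:w(0)\mapsto w(\tau/2)$ be the evolution operator of $Pw=0$ in $L^2(-1,4)$, with zero Dirichlet conditions. It is compact. Let $s_1\ge s_2\ge\dots$ be its singular values and $e_1,e_2,\dots$ orthonormal right singular vectors. We claim that
\begin{equation}\label{sing}
s_n\le e^{-\nu n^2\tau/16}.
\end{equation}
This is the usual volume argument (compare \cite[Chapter V]{Te}). We may suppose $s_n>0$. Let $V(t)$ be the Gram determinant of the solutions $w_1,\dots,w_n$ starting from $e_1,\dots,e_n$. Then $V(0)=1$, $V(\tau/2)=(s_1\cdots s_n)^2$, and $V>0$ on $[0,\tau/2]$. If $\phi_1,\dots,\phi_n$ is an orthonormal basis of the span of the $w_i(t)$, the min-max principle gives
$$\frac12(\log V)'=-\sum_{i=1}^n\int_{-1}^4\big(a|\phi_i'|^2+c\phi_i^2\big)\le-\nu\sum_{i=1}^n\Big(\frac{\pi i}5\Big)^2\le-\frac{\nu n^3}8 .$$
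Hence $s_n^n\le s_1\cdots s_n\le e^{-\nu n^3\tau/16}$, which is \eqref{sing}.

The Hobby--Rice theorem \cite{HR} states that, for any $k$ real integrable functions on an interval, some step function with values $\pm1$ and at most $k$ jumps is orthogonal to all of them. Let $\varsigma$ be such a step function for $e_1,\dots,e_k$. Then $\|\mathcal U\varsigma\|_2\le\sqrt5\,s_{k+1}$.

The function $u(0)+2\varsigma$ has the sign of $\varsigma$. Modify it by linear interpolation on very short intervals at the jumps and at the two endpoints. We obtain a continuous $y_0$, with at most $k+1$ sign changes, such that
$$y_0(-1)=u(0,-1),\qquad y_0(4)=0,\qquad\|y_0-u(0)-2\varsigma\|_2\le e^{-\nu k^2\tau/16}.$$
Let $y$ be the solution in $\cR$ with initial value $y_0$ and boundary values $u(t,-1)$ and $0$. Let $w$ solve $Pw=0$ with initial value $y_0-u(0)$ and zero boundary values. The maximum principle and \eqref{hypu} give $|y-u-w|\le\eta$. The standard $L^2$--$L^\infty$ estimate and \eqref{sing} give
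$$\|w(\tau)\|_\infty\le C\tau^{-1/4}\|\mathcal U(y_0-u(0))\|_2\le\ep_k .$$
This proves the lemma.
\end{proof}

\begin{lem}\label{osc}
There is $C_1>0$ such that, for every integer $k\ge1/\tau$, there are a solution $v$ in $\cR$ and points $3<x_1<\dots<x_{k+2}<4$ with
$$|v|\le1,\qquad v(0,\cdot)=0,\qquad v(\cdot,4)=0,\qquad v(\tau,x_i)=(-1)^ie^{-C_1k}.$$
\end{lem}

\begin{proof}
Put $n=2k+2$, $t_0=\tau-1/k$, $b_i=-2+(i-\frac12)/n$ and $\Theta(s)=(1-s^2)_+^3$. For $t_0\le t\le\tau$ and $1\le i\le n$, define
$$\psi_i(t,x)=e^{-C_2n^2(t-t_0)}\,\Theta\big(4n(x-b_i-5k(t-t_0))\big).$$
At each time, these $C^2$ functions have disjoint, ordered supports. The supports travel from $(-2,-1)$ at time $t_0$ to $(3,4)$ at time $\tau$. By \eqref{coef} we have $c\le n^2$, and
$$P\psi_i\le n^2e^{-C_2n^2(t-t_0)}\big[(1-C_2)\Theta+16a\,(C|\Theta'|-\Theta'')\big].$$
The expression $C|\Theta'|-\Theta''$ is nonpositive near $s=\pm1$, so it is bounded above by a multiple of $\Theta$. We fix $C_2$ so large that $P\psi_i\le0$.

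Let $v_i$ solve $Pv_i=0$ in $(t_0,\tau]\times(-2,4)$, with $v_i(t_0)=\psi_i(t_0)$ and zero boundary values. Then $v_i\ge0$ and $\sum_iv_i\le1$. On the chamber $\mathcal C=\{-2<z_1<\dots<z_n<4\}$, consider
$$\Psi(t,z)=\det\big(v_i(t,z_j)\big)_{i,j},\qquad\Pi(t,z)=\prod_{i=1}^n\psi_i(t,z_i).$$
For the parabolic operator
$$\partial_t-\sum_j\partial_{z_j}\big(a(z_j)\partial_{z_j}\big)+\sum_jc(t,z_j),$$
$\Psi$ is a solution and $\Pi$ is a subsolution. Both vanish on $\partial\mathcal C$. They agree at $t=t_0$, because only the identity permutation contributes to the determinant at that time. Thus $\Psi\ge\Pi$. In particular, the matrix $\mathsf M$ with entries $\mathsf M_{ji}=v_i(\tau,b_j+5)$ satisfies
$$\det\mathsf M\ge e^{-C_2n^3/k}\ge e^{-4C_2n^2}.$$

We now pass to a submatrix of maximal volume, a standard device in matrix approximation. Let $\Delta_l$ be the largest absolute value of an $l\times l$ minor of $\mathsf M$. The matrix is invertible and its rows have $\ell^1$ norm at most $1$, so $0<\Delta_l\le1$. The product of the $n/2$ ratios $\Delta_l/\Delta_{l-1}$, $k+2\le l\le n$, is at least $e^{-4C_2n^2}$. Hence, for some $l\ge k+2$,
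$$\Delta_l/\Delta_{l-1}\ge e^{-8C_2n}.$$
Take an $l\times l$ submatrix that realizes $\Delta_l$. By Cramer's rule, the entries of its inverse are at most $e^{8C_2n}$ in absolute value. So, at the $l$ points $b_j+5$ that correspond to its rows, any values of modulus at most $n^{-1}e^{-8C_2n}$ are attained at time $\tau$ by some $v=\sum_ip_iv_i$ with $|p_i|\le1$. Choose $C_1$ with $e^{-C_1k}\le n^{-1}e^{-8C_2n}$ for all $k\ge1$, and prescribe the alternating values.

We have $|v|\le1$. Since $v(t_0,\cdot)$ vanishes on $[-1,4]$, the extension of $v$ by zero to $0\le t<t_0$ is a solution in $\cR$.
\end{proof}

\begin{lem}\label{sup}
If $\tau$ is small enough, depending only on $\nu$, then
$$\max_{0\le x\le1}|u(\tau,x)|\le2e^{-\nu/(8\tau)}+e^{C/\tau}\eta .$$
\end{lem}

\begin{proof}
Let $k=\lceil16(C_1+1)/(\nu\tau)\rceil$, take $y$ and $v$ from Lemmas \ref{few} and \ref{osc}, and put $m=2e^{C_1k}(2\eta+\ep_k)$. We shall prove that
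\begin{equation}\label{goal}
|y(\tau,x_0)|\le e^{-\nu/(8\tau)}+m\qquad\text{for all }x_0\in[0,1].
\end{equation}
The lemma then follows from Lemma \ref{few}, because $e^{C_1k}\ep_k\le C\tau^{-1/4}e^{-k}$ and $1/\tau\le k\le C/\tau$.

We use two elementary facts.
\begin{itemize}
\item[(a)] Let $Z$ be continuous on $\cR$, with $PZ\le0$ classically in $(0,\tau]\times(-1,4)$. Then every component of $\{Z>0\}$ in $\cR$ meets the bottom or a lateral side of $\cR$. Otherwise $Z$ would have a positive local maximum in $(0,\tau]\times(-1,4)$, where $PZ\ge cZ>0$. These components are relatively open, hence path connected.
\item[(b)] Two paths in $\cR$ whose endpoints interlace on $\partial\cR$ intersect.
\end{itemize}

Suppose that \eqref{goal} fails at $x_0$. Changing the signs of $u$ and $y$ if necessary, we have $y(\tau,x_0)>e^{-\nu/(8\tau)}+m$. Let
$$q(t,x)=\exp\big(-\mu(x+1)+2\mu^2t/\nu\big),\qquad\mu=\frac{\nu}{4\tau}\ge1 .$$
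Then $Pq\ge0$, $q(t,-1)\ge1$ and $q(\tau,x_0)\le e^{-\nu/(8\tau)}$. So $Z=y-q-m$ is a subsolution which is negative on both lateral sides and positive at $(\tau,x_0)$. By (a), there is a path $\Gamma_0$ from $(\tau,x_0)$ to a point $(0,x_0')$ along which $y>m$.

Consider the solution $Y=y+mv$. Since $|v|\le1$, it is positive on $\Gamma_0$. It vanishes on the right side of $\cR$, and $Y(0,\cdot)=y(0,\cdot)$. Moreover $|y(\tau,\cdot)|\le2\eta+\ep_k<me^{-C_1k}$ on $[3,4]$, so
$$(-1)^iY(\tau,x_i)>0\qquad(0\le i\le k+2).$$

We construct, by induction, paths $\Gamma_i$ from $(\tau,x_i)$ to points $(0,x_i')$, such that $(-1)^iY>0$ on $\Gamma_i$ and $x_i'>x_{i-1}'$. Given $\Gamma_{i-1}$, let $\mathcal O$ be the component of $\{(-1)^iY>0\}$ that contains $(\tau,x_i)$. It is disjoint from $\Gamma_{i-1}$ and from the right side. By (b), it meets neither the left side nor the part $x\le x_{i-1}'$ of the bottom. By (a), it contains a point $(0,x_i')$ with $x_i'>x_{i-1}'$. We take for $\Gamma_i$ a path in $\mathcal O$ from $(\tau,x_i)$ to this point.

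Thus $y(0,\cdot)$ takes nonzero values of alternating signs at $x_0'<\dots<x_{k+2}'$. It has at least $k+2$ sign changes, which contradicts Lemma \ref{few}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
First, Lemma \ref{sup} remains true when $a$ is only $C^1$ and $c$ is only measurable, for solutions $u\in H^1(0,\tau;L^2)\cap L^2(0,\tau;H^2)$. Indeed, take smooth $a_n,c_n$ satisfying \eqref{coef}, with $a_n\to a$ in $C^1([-1,4])$ and $c_n\to c$ a.e. Let $u_n$ be the solution in $\cR$ for these coefficients that equals $u$ on the bottom and the lateral sides. Then $u_n-u$ has zero initial and boundary values, and its source $((a_n-a)u_x)_x-(c_n-c)u$ tends to $0$ in $L^2$. So $u_n-u\to0$ in $C([0,\tau];H^1_0)$, hence uniformly, and the estimate passes to the limit.

Now let $\tau=\nu/(16N)$, and suppose first that $G=0$. The function $u=e^{-(N^2+1)t}\varphi$ solves the equation with potential $c+N^2+1\in[1,\tau^{-2}]$. Also $|u|\le|\varphi|\le e^N|u|$ in $D$. Lemma \ref{sup}, applied on the time interval $[\tau/2,\tau]$, gives by homogeneity
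$$\max_{[0,1]}|u(\tau,\cdot)|\le2e^{-4N}\max_{[\tau/2,\tau]\times[-1,4]}|u|+e^{CN}\max_{[\tau/2,\tau]\times[3,4]}|u| .$$
Since the potential is nonnegative, $|u|$ is a subsolution of $\partial_t-\partial_x(a\partial_x)$. We apply the local maximum estimate for subsolutions \cite[Chapter VI]{Li} on parabolic cylinders of radius $\sqrt{\tau/2}$. It bounds the two maxima on the right by $C\tau^{-3/2}\iint_D|u|$ and $C\tau^{-3/2}\iint_{D'}|u|$. Therefore
$$\int_0^1|\varphi(\tau,x)|\,dx\le CN^{3/2}e^{-3N}\iint_D|\varphi|+e^{CN}\iint_{D'}|\varphi| ,$$
and the first coefficient is at most $e^{-N}$ for large $N$.

For general $G$, let $\varphi_1$ solve the equation in $D$ with source $G$ and zero initial and boundary values. Then $\|\varphi_1(t)\|_1\le e^{N^2\tau}\iint_D|G|\le e^N\iint_D|G|$ for $0\le t\le\tau$. Applying the previous estimate to $\varphi-\varphi_1$ finishes the proof.
\end{proof}

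\begin{thebibliography}{99}

\bibitem{ACF} F. Alabau-Boussouira, P. Cannarsa and G. Fragnelli, Carleman estimates for degenerate parabolic operators with applications to null controllability, \emph{J. Evol. Equ.} 6 (2006), 161--204.

\bibitem{Ba} V. Barbu, Exact controllability of the superlinear heat equation, \emph{Appl. Math. Optim.} 42 (2000), 73--89.

\bibitem{CMV} P. Cannarsa, P. Martinez and J. Vancostenoble, Carleman estimates for a class of degenerate parabolic operators, \emph{SIAM J. Control Optim.} 47 (2008), 1--19.

\bibitem{CDLV} P. P. de Carvalho, R. Demarque, J. L\'imaco and L. Viana, Null controllability and numerical simulations for a class of degenerate parabolic equations with nonlocal nonlinearities, \emph{NoDEA Nonlinear Differential Equations Appl.} 30 (2023).

\bibitem{Da} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.

\bibitem{DLV} R. Demarque, J. L\'imaco and L. Viana, Local null controllability for degenerate parabolic equations with nonlocal term, arXiv:1612.08774.

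\bibitem{DLV2} R. Demarque, J. L\'imaco and L. Viana, Local null controllability of coupled degenerate systems with nonlocal terms and one control force, arXiv:1805.10669.

\bibitem{DZZ} T. Duyckaerts, X. Zhang and E. Zuazua, On the optimality of the observability inequalities for parabolic and hyperbolic systems with potentials, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 25 (2008), 1--41.

\bibitem{FZ} E. Fern\'andez-Cara and E. Zuazua, Null and approximate controllability for weakly blowing up semilinear heat equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000), 583--616.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{HR} C. R. Hobby and J. R. Rice, A moment problem in $L_1$ approximation, \emph{Proc. Amer. Math. Soc.} 16 (1965), 665--670.

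\bibitem{IY} O. Yu. Imanuvilov and M. Yamamoto, Carleman inequalities for parabolic equations in Sobolev spaces of negative order and exact controllability for semilinear parabolic equations, \emph{Publ. Res. Inst. Math. Sci.} 39 (2003), 227--274.

\bibitem{KM} S. Karlin and J. McGregor, Coincidence probabilities, \emph{Pacific J. Math.} 9 (1959), 1141--1164.

\bibitem{LB} K. Le Balc'h, Global null-controllability and nonnegative-controllability of slightly superlinear heat equations, \emph{J. Math. Pures Appl.} 135 (2020), 103--139.

\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{LBSY} J. L\'imaco, J. C. Barreira, S. Silva and L. P. Yapu, Hierarchical null controllability of a degenerate parabolic equation with nonlocal coefficient, arXiv:2509.19505.

\bibitem{Ma} H. Matano, Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 29 (1982), 401--441.

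\bibitem{NPS} F. Nazarov, L. Polterovich and M. Sodin, Sign and area in nodal geometry of Laplace eigenfunctions, \emph{Amer. J. Math.} 127 (2005), 879--910.

\bibitem{Te} R. Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, 1997.

\bibitem{Zhu} X. Zhu, Observability from measurable sets for one-dimensional heat equations with bounded spacetime potentials, arXiv:2610.05704.

\end{thebibliography}

\end{document}
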